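# Linear Threshold Degree and Optimal Discrepancy of Shallow Circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Constant-depth circuits on $n$ variables are known to reach threshold degree $n^{1-\delta}$ and sign-rank $\exp(n^{1-\delta})$ for every fixed $\delta>0$. We remove $\delta$ for circuits of quasipolynomial size. We show that depth-three circuits of polylogarithmic bottom fan-in attain threshold degree $(1/2-o(1))n$, sign-rank $2^{(1/2-o(1))n}$, and discrepancy $2^{-(1/2-o(1))n}$. The last exponent is the best possible for any matrix. The second level of the communication polynomial hierarchy therefore contains a function of unbounded-error complexity $\Theta(n)$. Furthermore, DNF formulas of polylogarithmic width attain approximate degree $(1/2-o(1))n$ and approximate rank $2^{(1-o(1))n}$. All these functions also have polynomial-size circuits of depth $O(\log\log\log n)$. One step of the proofs matches power sums, as in lower bounds for Rényi entropy estimation.

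## I. Introduction

### A. Threshold degree and sign-rank

The *threshold degree* $\deg_\pm(f)$ of $f:\{0,1\}^n\to\{0,1\}$ is the least degree of a real polynomial that is positive on $f^{-1}(1)$ and negative on $f^{-1}(0)$. The *sign-rank* $\mathrm{rk}_\pm(F)$ of $F:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$ is the least rank of a real matrix that is positive on $F^{-1}(1)$ and negative on $F^{-1}(0)$. Upper bounds on these measures give learning algorithms [13], and lower bounds limit threshold circuits [12]. Up to an additive constant, $\log\mathrm{rk}_\pm(F)$ is the unbounded-error communication complexity of $F$ [17].

Their values for constant-depth AND/OR/NOT circuits have been studied since Minsky and Papert [15] found a depth-two formula of threshold degree $\Omega(n^{1/3})$. Babai, Frankl, and Simon [5] asked how unbounded-error communication compares with the communication polynomial hierarchy, which consists of constant-depth, quasipolynomial-size circuits over rectangles. Razborov and Sherstov [18] separated the two with a sign-rank bound of $\exp(\Omega(n^{1/3}))$.

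Bun and Thaler [8] introduced an iterative construction that gives approximate degree $n^{1-\delta}$, both for polynomial-size circuits of constant depth and for quasipolynomial-size DNFs. They later obtained discrepancy $\exp(-n^{1-\delta})$ [10]. Sherstov and Wu [22] proved threshold degree $n^{1-\delta}$ and sign-rank $\exp(n^{1-\delta})$ in depth $O(1/\delta)$, and Sherstov [21] proved approximate degree $n^{1-\delta}$ for DNFs of constant width.

However, none of these bounds is linear. The possibility of linear threshold degree is noted in [22], and that of margin complexity $\exp(\Theta(n))$, equivalently discrepancy $\exp(-\Theta(n))$, in depth three is raised in [9]. To our knowledge, both were open even for quasipolynomial size and arbitrary constant depth. In particular, the largest unbounded-error complexity in the communication polynomial hierarchy was unknown.

### B. Definitions and results

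We settle these questions for quasipolynomial size. Logarithms are to base 2.

The *approximate degree* $\widetilde\deg(f)$ is the least degree of a polynomial within $1/3$ of $f$ at every point. The *approximate rank* $\widetilde{\mathrm{rk}}(F)$ is the least rank of a matrix within $1/3$ of $F$ in every entry. The *discrepancy* is
$$
\mathrm{disc}(F)=\min_\pi\max_{R}\Big|\sum_{(x,y)\in R}\pi(x,y)\,(2F(x,y)-1)\Big|,
$$
where $\pi$ ranges over distributions and $R$ over rectangles.

For every large $n$ we construct functions $f_n,g_n$ on $n$ bits and $F_n,G_n$ on $n+n$ bits. The functions $g_n,G_n$ are DNFs of width $(\log n)^{O(1)}$. The functions $f_n,F_n$ are ANDs of at most $n$ such DNFs.

For polynomials, Theorem 13 shows that
$$
\deg_\pm(f_n)\ge(1/2-o(1))\,n,\qquad \widetilde\deg(g_n)\ge(1/2-o(1))\,n .
$$
For comparison, almost all Boolean functions have threshold degree $\lfloor n/2\rfloor$ or $\lceil n/2\rceil$ [4]. Depth three is needed for the first bound, as DNFs with $m$ terms have threshold degree $O(n^{1/3}\log m)$ [13]. Growing width is needed for the second, as DNFs of constant width $w$ have approximate degree $O(n^{w/(w+1)})$ [20].

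For matrices, Theorem 15 shows that
$$
\mathrm{disc}(F_n)\le2^{-(1/2-o(1))n},\qquad
\mathrm{rk}_\pm(F_n)\ge2^{(1/2-o(1))n},\qquad
\widetilde{\mathrm{rk}}(G_n)\ge2^{(1-o(1))n}.
$$
The first and third exponents are optimal, since every $2^n\times2^n$ Boolean matrix has discrepancy $\Omega(2^{-n/2})$ [14] and rank at most $2^n$. The second matches Forster's bound for inner product [11]. As $F_n$ is an AND of ORs of quasipolynomially many rectangles, the largest unbounded-error complexity in the hierarchy is $\Theta(n)$.

The size can be brought close to polynomial. Theorem 12 gives an absolute constant $C$ such that, for every integer $t\ge1$, all four functions have circuits of
$$
\text{depth } Ct\quad\text{and size } 2^{\,C(\log n)^{1+2^{-t}}}. \tag{1}
$$
Thus size $2^{O((\log n)^{1+\epsilon})}$ suffices in constant depth for any fixed $\epsilon>0$, and polynomial size suffices in depth $O(\log\log\log n)$.

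We do not obtain polynomial size and constant depth simultaneously, and that case remains open. Our circuits are chosen by the probabilistic method.

### C. The encoders

Call two distributions on strings *$D$-matched* if their marginals agree on every set of fewer than $D$ coordinates. Polynomials of degree less than $D$ cannot tell such distributions apart [7]. We encode one bit into a matched pair from which it can be decoded using short certificates.

*a) Sparse sharing.* Acharya, Orlitsky, Suresh, and Tyagi [1] prove lower bounds for Rényi entropy estimation by constructing two vectors whose low-order power sums agree; see also [24], [25]. They also exploit the fact that falling powers of multiplicities measure integer power sums. Similar quantities arise for a random set of *tokens*. A small part of the set reveals only falling powers of its multiplicities. We match the power sums of multiplicity one by those of rare, large multiplicities, and so hide a symbol from a large alphabet using $O(1)$ tokens on average.

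*b) Hashing.* The tokens of all symbols are stored together in hash tables, as in a Bloom filter [6]. Alternating a sparse encoding with compression is the scheme of [8], [21], [22]. There, each round lengthens the input by a factor that grows with $n$. Our round multiplies both the length and the decoder's width by constants, and it does not amplify errors. We can therefore run $O(\log\log n)$ rounds at polylogarithmic total cost.

*c) Sparse linear codes.* A final step removes the polylogarithmic loss. It combines coset coding [16] with distance amplification in the spirit of [3].

Table I compares the bounds.

| Measure | Circuit used here | Earlier bound | This paper | Limit |
|---|---|---|---|---|
| $\widetilde\deg$ | DNF | $n^{1-\delta}$ [8], [21] | $(1/2-o(1))n$ | $n$ |
| $\deg_\pm$ | depth 3 | $n^{1-\delta}$ [22] | $(1/2-o(1))n$ | $n$ |
| $\log\widetilde{\mathrm{rk}}$ | DNF | $n^{1-\delta}$ [19], [21] | $(1-o(1))n$ | $n$ |
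| $\log(1/\mathrm{disc})$ | depth 3 | $n^{1-\delta}$ [10], [22] | $(1/2-o(1))n$ | $n/2+O(1)$ |
| $\log\mathrm{rk}_\pm$ | depth 3 | $n^{1-\delta}$ [22] | $(1/2-o(1))n$ | $n$ |

*Table I: Lower bounds for constant-depth circuits of quasipolynomial size.*

### D. Organization

Section II collects four auxiliary lemmas. Section III constructs and iterates the encoder. Section IV defines the four functions and proves the lower bounds.

## II. Technical preliminaries

Besides the inequalities of Hoeffding and McDiarmid, we use the following Chernoff bound. If $X$ is a sum of independent indicators, then
$$
\Pr(X\ge t)\le2^{-t}\qquad\text{for } t\ge6\,\mathbb E X. \tag{2}
$$
We write $t^{\underline r}=t(t-1)\cdots(t-r+1)$.

### A. Matching power sums

The weights below have the form $1/p'(t_j)$, up to simple factors, as in the lower bound of [1]. Placing the nodes at squares follows Špalek [23].

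**Lemma 1.** *Let $s,L\ge2$ be integers, $t_j=Lj^2$ for $j\in[s]$, and $T=Ls^2$. There are reals $w_1,\dots,w_s$ such that*
$$
\sum_j w_jt_j^r=1\quad(2\le r\le s),\qquad \sum_j|w_j|\le\frac3{L^2},\qquad \min_j|w_j|\ge T^{-s-1}.
$$

*Proof.* Let $p(z)=\prod_j(z-t_j)$ and
$$
c_j=\frac{p(1)}{(1-t_j)\,p'(t_j)}=\prod_{i\ne j}\frac{1-t_i}{t_j-t_i},\qquad w_j=\frac{c_j}{t_j^2}.
$$
Lagrange interpolation of $z^{r-2}$ at $z=1$ gives the first claim. Next,
$$
|c_j|\le\prod_{i\ne j}\frac{i^2}{|i^2-j^2|}=\frac{2\,(s!)^2}{(s-j)!\,(s+j)!}\le2,
$$
so $\sum_j|w_j|\le2L^{-2}\sum_jj^{-4}\le3L^{-2}$. Finally, each of the $s-1$ factors of $c_j$ has absolute value at least $1/T$. ∎

### B. Sets with large unions

**Lemma 2.** *Let $q\ge5$ and $V=[7]\times\mathbb Z_{q^4}$. There are $\sigma_i(a)\in\mathbb Z_{q^4}$, for $i\in[7]$ and $a\in[q]$, such that the sets*
$$
\Gamma(a,r)=\{(i,\,r+\sigma_i(a)):i\in[7]\},\qquad r\in\mathbb Z_{q^4},
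$$
*have the following property: any $j$ of them with distinct values of $a$ cover at least $4j$ elements.*

*Proof.* Choose the $\sigma_i(a)$ independently and uniformly. Fix $j\le q$ pairs $(a,r)$ with distinct $a$, and reveal their $7j$ elements in order. Each repeats an earlier element with conditional probability at most $q^{-3}$. Hence there are $3j$ or more repeats with probability at most $2^{7j}q^{-9j}$. There are at most $q^{5j}$ choices of pairs, and $\sum_{j\ge1}(128/q^4)^j<1$. ∎

### C. Removing a rare event

A very unlikely event can be removed from a product distribution without changing its small marginals. This plays the role of the corrections to dual polynomials in [18], [8], [22].

**Lemma 3.** *Let $P=P_1\times\dots\times P_\ell$ be a distribution on a finite product space, with every point having mass at least $\lambda$ under its factor $P_i$. Let $1\le K\le\ell$ be an integer and let the event $E$ satisfy*
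$$
P(E)\,\Big(\frac{e\ell}{K\lambda}\Big)^K\le\frac12 .
$$
*Then some distribution supported outside $E$ has the same marginals as $P$ on every $K$ coordinates.*

*Proof.* Let $\Pi$ be the orthogonal projection in $L^2(P)$ onto the span of the functions of at most $K$ coordinates. Its kernel with respect to $P$ is
$$
\sum_{|S|\le K}\ \prod_{i\in S}\Big(\frac{\mathbf 1[\omega_i=\omega_i']}{P_i(\omega_i)}-1\Big),
$$
which is at most $(e\ell/(K\lambda))^K$ in absolute value. Therefore $\|\Pi(\mathbf 1_Eu)\|_\infty\le\|u\|_\infty/2$ for every $u$.

It follows that $u\mapsto\Pi(\mathbf 1_E(1+u))$ is a contraction of the unit ball of $L^\infty$. Let $u$ be its fixed point, and put $h=(1-\mathbf 1_E)(1+u)\ge0$. Since $\Pi u=u$, we have $\Pi h=1+u-u=1$. Thus $hP$ is the required distribution. ∎

### D. Approximate majority

The next lemma is a simple case of Ajtai's construction [2].

**Lemma 4.** *For large $k$ there is a function $\mathrm{Maj}$ on $k$ bits that equals $b$ on every string within distance $k/\log^2k$ of $b^k$, for $b\in\{0,1\}$. It is an AND of $2k$ DNFs, each with $2k$ terms of width at most $\lceil\log k\rceil$.*

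*Proof.* Let each term be an AND of $\lceil\log k\rceil$ independently chosen random variables. A string close to $1^k$ satisfies a term with probability at least $1/2$, so it is rejected with probability at most $2k\cdot4^{-k}$. A string close to $0^k$ satisfies a term with probability at most $k^{-2}$, and a DNF with probability at most $1/2$, so it is accepted with probability at most $4^{-k}$. A union bound over $2^k$ strings completes the proof. ∎

## III. Performance of the encoders

In Sections III-A to III-C, $B$ is an integer exceeding a sufficiently large absolute constant, and asymptotic notation refers to $B\to\infty$. Put
$$
q=B^4,\qquad s=B^2,\qquad L=B^{10},\qquad T=Ls^2=B^{14}.
$$
We do not optimize the exponents.

### A. Sparse sharing of one symbol

Take $V$ and $\Gamma$ from Lemma 2. Elements of $V$ are *shares*, and the elements of $\{v\}\times[T]$ are the *tokens* of share $v$. The number of tokens is $M=7q^4T\le B^{31}$. A set of tokens is *light for $a$* if, for some $r$, it consists of exactly one token from each share in $\Gamma(a,r)$.

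**Lemma 5.** *There are distributions $\lambda_a$, $a\in[q]$, on sets of tokens such that:*

1. *the joint law of the membership indicators of any $s$ tokens does not depend on $a$;*
2. *a set drawn from $\lambda_a$ has at most $7T$ tokens, and is light for $a$ with probability at least $1-6B^{-16}$;*
3. *every set in the support of $\lambda_a$ has probability at least $2^{-B^{15}}$.*

*Proof.* Let $\nu_{a,t}$ be the following law. Choose $r$ uniformly, and then choose $t$ distinct tokens uniformly from each share in $\Gamma(a,r)$, independently across shares. With $t_j,w_j$ from Lemma 1, define
$$
\lambda_a=\frac1Z\Big(\nu_{a,1}-\sum_jw_j\,\nu_{a,t_j}+\sum_{a'\in[q]}\sum_j|w_j|\,\nu_{a',t_j}\Big). \tag{3}
$$
After collecting terms, all coefficients are nonnegative. The normalizer $Z$ does not depend on $a$, and
$$
1\le Z\le1+3(q+1)/L^2\le1+6B^{-16}.
$$
This proves the second claim. Every nonzero coefficient of $\lambda_a$ is at least $T^{-s-1}/2$, and every atom of $\nu_{a',t}$ has mass at least $q^{-4}2^{-7T}$. This proves the third.

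For the first claim, it suffices to show that the probability of containing a given set $S$ of at most $s$ tokens does not depend on $a$. If $S$ has $s_v$ tokens in share $v$, then under $\nu_{a,t}$ this probability is
$$
\Pr_r\big(\{v:s_v>0\}\subseteq\Gamma(a,r)\big)\cdot\pi_S(t),\qquad\text{where }\ \pi_S(t)=\prod_v\frac{t^{\underline{s_v}}}{T^{\underline{s_v}}}.
$$
If $S$ meets at most one share, the first factor is $1$ or $q^{-4}$, regardless of $a$.

Otherwise $\pi_S$ is a linear combination of $t^2,\dots,t^s$. Lemma 1 gives $\pi_S(1)=\sum_jw_j\pi_S(t_j)$, so the contributions of the first two terms in (3) cancel. The last term does not involve $a$. ∎

In particular, the expected number of tokens is at most $7+42TB^{-16}\le8$.

### B. Hashing the tokens

Fix positive integers $\ell,D$ with
$$
B^{1000}D\le\ell\le2^B. \tag{4}
$$
Give each *position* $i\in[\ell]$ its own copy of the $M$ tokens. For $y\in[q]^\ell$, let $P_y=\lambda_{y_1}\times\dots\times\lambda_{y_\ell}$, and call the tokens that are drawn *active*.

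Take 100 tables, each with $m=\lceil\ell/B\rceil$ *buckets*, and divide each bucket into $B^2$ numbered *cells*. A table has between $\ell B$ and $2\ell B$ cells. A *hash* assigns to every token one cell in each table. A token *touches* the buckets containing its cells.

Given the active tokens, a cell is *occupied* if it is assigned to an active token. An active token is *bad* if one of its buckets is touched by more than $60B$ active tokens. An inactive token is *bad* if at least 50 of its cells are occupied.

**Lemma 6.** *There is a hash with the following properties.*

1. *Every bucket is touched by at most $B^{33}$ tokens, and by at most two tokens of any one position.*
2. *For every set $R$ of $BD$ buckets, fewer than $D$ positions have more than $s$ tokens touching $R$.*
3. *For every set $U$ of at most $\ell$ cells, at most $|U|$ tokens have 50 or more cells in $U$.*
4. *For every $y$, the expected number of bad tokens under $P_y$ is at most $\ell/B^2$.*

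*Proof.* Choose all cells independently and uniformly. We show that the four properties hold together with probability $1-o(1)$.

*Property 1.* A bucket is touched by at most $BM\le B^{32}$ tokens in expectation, and there are at most $\ell\le2^B$ buckets. The first part follows from (2). The second part fails with probability at most $100\,\ell M^3/m^2\le100B^{95}/\ell$.

*Property 2.* Let $\rho=\ell/D\ge B^{1000}$. A token touches a fixed $R$ with probability at most $BD/m\le B^2/\rho$. So a position has more than $s$ such tokens with probability at most $(MB^2/\rho)^s\le\rho^{-s/2}$, independently across positions. There are at most $(100em/(BD))^{BD}\le\rho^{BD}$ choices of $R$, and at most $(e\rho)^D\le\rho^{2D}$ sets of $D$ positions. The failure probability is at most $\rho^{(B+2-B^2/2)D}$.

*Property 3.* The empty set is trivial. For $1\le u\le\ell$, the probability that some $u$ tokens each have 50 cells in some common set of $u$ cells is at most
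$$
\Big[\frac{200e\,\ell B}{u}\cdot\frac{e\,\ell M}{u}\cdot2^{100}\Big(\frac u{\ell B}\Big)^{50}\Big]^u\le\big(O(B^{-18})\big)^u .
$$
The sum over $u$ is $o(1)$.

*Property 4.* First fix a single $y$. By Hoeffding's inequality, more than $9\ell$ tokens are active with probability at most $\exp(-2\ell/(7T)^2)\le B^{-50}$.

Condition on an active set of size at most $9\ell$, and use the randomness of the hash. An inactive token is bad with probability at most $2^{100}(9/B)^{50}$. A bucket of an active token is touched by at most $9B$ other active tokens in expectation, so by (2) the token is bad with probability at most $100\cdot2^{-60B}$. The expected number of bad tokens is thus $O(\ell MB^{-50})=O(\ell B^{-19})$. By Markov's inequality, the claim holds for this $y$ with probability $1-o(1)$.

Whether a token is bad depends only on the activity of the tokens touching its 100 buckets. Under Property 1, these include at most $200\le s$ tokens of each position. By Lemma 5, the probability of being bad is then the same for every $y$. ∎

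### C. One round

We identify a string $y\in\Sigma^\ell$ with the set $\{(i,y_i):i\in[\ell]\}$. A decoder acts on arbitrary sets of such pairs, viewed as indicator vectors, and $\triangle$ denotes symmetric difference.

**Theorem 7.** *Assume (4), and let $|\Sigma|\le B^4$. There are a length $\ell'$ with $\ell\le\ell'\le12000\,\ell$, an alphabet $\Sigma'$ of size $B^2+1$, a randomized map $\mathrm{Enc}:\Sigma^\ell\to(\Sigma')^{\ell'}$, and a map $\mathrm{Dec}$ from subsets of $[\ell']\times\Sigma'$ to subsets of $[\ell]\times\Sigma$, such that:*

1. *each output bit of $\mathrm{Dec}$ is a monotone DNF of width at most $700$ with at most $B^{1000}$ terms;*
2. *$\mathrm{Enc}$ maps $D$-matched distributions to $BD$-matched distributions;*
3. *for every $y$, every $x$ in the support of $\mathrm{Enc}(y)$, and every $z$ with $|z\triangle x|\le\ell$,*
$$
|\mathrm{Dec}(z)\,\triangle\,y|\le|z\triangle x|+\ell/B .
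$$

*Proof.* Regard $\Sigma$ as a subset of $[q]$, and fix the hash of Lemma 6.

*The encoder.* Call position $i$ *heavy* if its active set is not light for $y_i$, and let
$$
Y=\#\{\text{bad tokens}\}+q\cdot\#\{\text{heavy positions}\}.
$$
Under $P_y$ we have $\mathbb EY\le\ell B^{-2}+6\ell B^{-12}\le\ell/(2B)$. The tokens of one position touch at most $100M$ buckets. Changing its active set therefore changes $Y$ by at most $100MB^{33}+q\le B^{65}$. McDiarmid's inequality gives
$$
P_y(Y>\ell/B)\le\exp\big(-\ell/(2B^{132})\big).
$$
For $K=\lfloor\ell/B^{200}\rfloor$ and $\lambda=2^{-B^{15}}$,
$$
\big(e\ell/(K\lambda)\big)^K\le\exp(B^{15}K)\le\exp(\ell/B^{185}).
$$
By Lemma 3, there is a law $P_y'$ under which $Y\le\ell/B$ always holds, and which agrees with $P_y$ on every $K$ positions.

To encode $y$, draw the active tokens from $P'_y$. Give each bucket $60B$ *slots*. Go through the active tokens touching the bucket in a fixed order, and write the cell number of each in the next free slot, stopping if the slots run out. Leave unused slots blank. The output is the string of all slots, so $\Sigma'=[B^2]\cup\{\text{blank}\}$ and $\ell'=6000mB$.

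*Matching.* Any set of fewer than $BD$ slots lies in a set $R$ of $BD$ buckets. Their contents are determined by the activity of the tokens touching $R$. These tokens belong to at most $B^{34}D\le K$ positions, so their joint law can be computed under $P_y$.

Under $P_y$ the positions are independent. A position with at most $s$ tokens touching $R$ contributes a law that does not depend on its symbol. By Property 2 of Lemma 6, the law of the slots depends on $y$ only through a fixed set of fewer than $D$ coordinates. This proves the second claim.

*The decoder.* Given $z$, define the following.

- A cell is *seen* if $z$ contains the pair formed by some slot of its bucket and its cell number.
- A token is *seen* if all its 100 cells are seen.
- A share of position $i$ is *seen* if one of its tokens is seen.
- $(i,a)\in\mathrm{Dec}(z)$ if, for some $r$, all seven shares of position $i$ in $\Gamma(a,r)$ are seen.

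This is a monotone DNF of width at most 700 with at most $q^4T^7(60B)^{700}\le B^{1000}$ terms.

*Errors.* Fix an active set in the support of $P'_y$ that produces $x$. Call a token *wrong* if it is seen and inactive, or unseen and active.

Let $U$ be the set of seen, unoccupied cells. Each is seen through a different element of $z\setminus x$, so $|U|\le|z\setminus x|\le\ell$. A seen inactive token that is not bad has more than 50 cells in $U$. By Property 3 of Lemma 6, there are at most $|z\setminus x|$ such tokens.

An active token that is not bad was written into a slot of each of its buckets. If it is unseen, one of the corresponding pairs lies in $x\setminus z$. Different tokens use different slots, so there are at most $|x\setminus z|$ such tokens. Altogether,
$$
\#\{\text{wrong tokens}\}\le|z\triangle x|+\#\{\text{bad tokens}\}. \tag{5}
$$

Consider a position $i$ that is not heavy, with active shares $\Gamma(y_i,r)$. If $(i,y_i)\notin\mathrm{Dec}(z)$, one of its active tokens is unseen. Suppose that $j\ge1$ values other than $y_i$ are accepted at $i$. Apply Lemma 2 to their accepting sets together with $\Gamma(y_i,r)$. It shows that at least $4(j+1)-7\ge j$ shares outside $\Gamma(y_i,r)$ are seen, and each of them contains a seen inactive token.

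Hence such a position contributes to $\mathrm{Dec}(z)\triangle y$ at most its number of wrong tokens. A heavy position contributes at most $q$. By (5), $|\mathrm{Dec}(z)\triangle y|\le|z\triangle x|+Y$, and $Y\le\ell/B$. ∎

### D. Iterating the round

**Theorem 8.** *There is an integer $A$ such that the following holds for all large $k$. Put*
$$
\Lambda=\lceil\log k\rceil^A,\qquad N=k\Lambda,\qquad d=\lceil k/\Lambda\rceil .
$$
*There are $d$-matched distributions $\mu_0,\mu_1$ on $\{0,1\}^N$ and a map $\Phi:\{0,1\}^N\to\{0,1\}^k$ whose coordinates are monotone DNFs of width at most $\Lambda$. If $z$ is within distance $d$ of the support of $\mu_b$, then $\Phi(z)$ is within distance $k/\log^2k$ of $b^k$.*

*Proof.* Start with $\ell_0=k$, $\Sigma_0=\{0,1\}$, and $D_0=1$. The point masses at $0^k$ and $1^k$ are trivially 1-matched. Define
$$
\rho_j=k/D_j,\qquad B_j=\lfloor\rho_j^{1/1000}\rfloor,\qquad D_{j+1}=B_jD_j,
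$$
and let $J$ be the first index with $\rho_J\le\Lambda$. For $j<J$ we have $B_j\ge\rho_j^{1/2000}$, so
$$
\rho_{j+1}\ge\rho_j^{0.999},\qquad \log\rho_j\le(1-1/2000)^j\log k. \tag{6}
$$
Hence $J\le1+2000\ln\log k$. It follows that $12000^J\le(\log k)^{A_0}$ for an integer $A_0$ that does not depend on $A$. Choose $A=2000(A_0+4)$, so that $B_j\ge(\log k)^{A_0+4}$ for $j<J$.

In round $j=0,\dots,J-1$, apply Theorem 7 with $B_j,D_j,\ell_j,\Sigma_j$ to obtain $\ell_{j+1},\Sigma_{j+1}$. Condition (4) holds because
$$
B_j^{1000}D_j\le k\le\ell_j\le k(\log k)^{A_0}\le2^{B_j}.
$$
For $1\le j\le J$, inequality (6) gives $|\Sigma_j|=B_{j-1}^2+1\le\rho_j^{0.003}$. This is at most $B_j^4$ for $j<J$, as Theorem 7 requires, and at most $\sqrt\Lambda$ for $j=J$.

Let $\mu_b$ be the law of the indicator vector of the final encoding of $b^k$. Its length is $\ell_J|\Sigma_J|\le N$, and we pad it to length $N$ with zeros that the decoder ignores. Each bit depends on one symbol and $D_J\ge d$, so $\mu_0,\mu_1$ are $d$-matched.

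Let $\Phi_i(z)$ indicate that $(i,1)$ belongs to the output of the composed decoders. Its width is at most $700^J\le\Lambda$. Decoding starts with at most $d$ errors, and round $j$ adds at most $\ell_j/B_j\le k/\log^4k$. By induction the total never exceeds
$$
d+Jk/\log^4k\le k/\log^2k,
$$
which also verifies the hypothesis $|z\triangle x|\le\ell_j$ in each round. ∎

Later rounds have smaller decoders, so more of them can be merged into a single DNF.

**Lemma 9.** *For every integer $t\ge1$, the map $\Phi$ has a circuit of depth $O(t)$ and size $2^{O((\log k)^{1+2^{-t}})}$, with absolute implied constants.*

*Proof.* The DNFs of round $j$ and of all later rounds have at most $\rho_j$ terms. Expanding $h$ consecutive rounds starting at $j$ gives DNFs whose number of terms has logarithm at most
$$
(1+700+\dots+700^{h-1})\log\rho_j\le700^h\log\rho_j .
$$
Define $\theta,\kappa>0$ by $700^\theta=(\log k)^{2^{-t}}$ and $700^{-\kappa}=1-1/2000$. Divide the rounds into consecutive groups. The group starting at $j$ has $1+\lfloor\theta+\kappa j\rfloor$ rounds, except that the last may have fewer.

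By (6), each group is computed by at most $k^2$ DNFs, each with at most $2^{700(\log k)^{1+2^{-t}}}$ terms. The first $i$ full groups contain at least $\theta(1+\kappa)^{i-1}$ rounds. Since $J/\theta=O(2^t)$, there are $O(t)$ groups. ∎

## IV. Lower bounds on degree and rank

Let $n$ be large, $\beta=\lceil\log n\rceil$, and $k=\lfloor n/\beta^{A+4}\rfloor$. The parameters of Theorem 8 then satisfy
$$
N\le n/\beta^4,\qquad n/d=(\log n)^{O(1)} .
$$
For a real function $\varphi$ on $\{0,1\}^N$, write $\hat\varphi(S)=\mathbb E_z[\varphi(z)(-1)^{\sum_{i\in S}z_i}]$.

### A. Two witnesses

Averaging over the coordinates of $\Phi$, we find one coordinate $g=\Phi_i$ with $\mathbb E_{\mu_1}g-\mathbb E_{\mu_0}g\ge1-2/\log^2k$. The function $\varphi=2^N(\mu_1-\mu_0)$ therefore satisfies
$$
\mathbb E[\varphi g]\ge\tfrac{11}{12},\qquad \mathbb E|\varphi|\le2,\qquad \hat\varphi(S)=0\ \text{ for }|S|<d, \tag{7}
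$$
with expectations over the uniform distribution.

Let $f=\mathrm{Maj}\circ\Phi$. Then $f=b$ at every point within distance $d$ of the support of $\mu_b$. For sign-rank we need a witness that is nowhere very small [18]. We get it by passing from local to global smoothness, as in [22].

**Lemma 10.** *There is $\psi:\{0,1\}^N\to\mathbb R$ with $\hat\psi(S)=0$ for $|S|<d$ and*
$$
2^{-5N}\le(2f(z)-1)\,\psi(z)\le1\qquad\text{for all } z .
$$

*Proof.* Let $\mathcal B$ be the set of strings of weight at most $d$. Let $\mu_b'$ be the law of $z\oplus e$, where $z\sim\mu_b$ and $e$ is independent and uniform in $\mathcal B$. The laws $\mu'_0,\mu'_1$ are $d$-matched, and $\mu_b'$ is supported on $f^{-1}(b)$. Choose $z^*$ with $\mu_0(z^*)\ge2^{-N}$. Then $\mu_0'\ge4^{-N}$ on $z^*\oplus\mathcal B$.

Identify strings with subsets of $[N]$. By Möbius inversion, every polynomial $p$ of degree at most $d$ satisfies
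$$
p(z)=\sum_{e\in\mathcal B}c(z,e)\,p(e),\qquad c(z,e)=\sum_{e\subseteq S\subseteq z,\ |S|\le d}(-1)^{|S|-|e|},
$$
and $|c(z,e)|\le2^N$. Put $u=2^{-N}(2f-1)$. Define $\xi$ to vanish outside $z^*\oplus\mathcal B$, and set
$$
\xi(z^*\oplus e)=\sum_zu(z)\,c(z\oplus z^*,e),\qquad e\in\mathcal B .
$$
Applying the inversion formula to $p(z^*\oplus\cdot)$ shows that $u-\xi$ is orthogonal to all polynomials of degree at most $d$. Moreover $|\xi|\le2^N$, and hence $|\xi|\le8^N\mu_0'$ pointwise.

The function $8^N(\mu_1'-\mu_0')+u-\xi$ is thus orthogonal to polynomials of degree less than $d$. It is at least $2^{-N}$ on $f^{-1}(1)$, at most $-2^{-N}$ on $f^{-1}(0)$, and at most $16^N$ in absolute value. Dividing by $16^N$ gives $\psi$. ∎

### B. Removing the polylogarithmic loss

**Lemma 11.** *Let $W$ be a finite vector space over $\mathbb F_2$, let $\mathrm{wt}:W\to[0,1]$ have mean $\bar w$, and let $m$ be an integer with $\beta^2N\le m\le n$. There are $v_1,\dots,v_N\in W^m$, each with $(\log n)^{O(1)}$ nonzero coordinates, such that for every $S\subseteq[N]$ with $|S|\ge d$,*
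$$
\sum_{j=1}^m\mathrm{wt}\Big(\sum_{i\in S}v_{ij}\Big)\ge\Big(\bar w-\frac2\beta\Big)m .
$$

*Proof.* Independently for all $i,j$, let $v_{ij}$ be uniform in $W$ with probability $\beta/d$, and zero otherwise. By (2), with probability $1-o(1)$ every $v_i$ has at most $6\beta n/d+2\beta$ nonzero coordinates.

For $|S|\ge d$, the sums $\sum_{i\in S}v_{ij}$ are independent across $j$. Each is drawn uniformly from $W$ with probability at least $1-e^{-\beta}$, so its expected weight is at least $\bar w-1/\beta$. By Hoeffding's inequality, the claim fails for $S$ with probability at most $e^{-2m/\beta^2}\le e^{-2N}$. There are at most $2^N$ sets $S$. ∎

We use the lemma twice. All arithmetic in the following two maps is over $\mathbb F_2$.

First take $W=\mathbb F_2$ with the Hamming weight, and $m=n-N$. Define $H:\{0,1\}^n\to\{0,1\}^N$ by
$$
H_i(x)=x_i+\sum_jv_{ij}\,x_{N+j}.
$$
For $|S|\ge d$, the sum $\sum_{i\in S}H_i$ is a parity of at least
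$$
r_1=(1/2-2/\beta)(n-N)=(1/2-o(1))\,n
$$
variables.

Next let $W$ be the space of $\beta\times\beta$ matrices, with $\mathrm{wt}=\mathrm{rank}/\beta$ and $m=\lfloor(n-N)/\beta\rfloor$. The kernel of a uniform matrix has expected size below 2, so its expected dimension is below 1. Hence $\bar w\ge1-1/\beta$. Let $A_i$ be the $n\times n$ block-diagonal matrix whose blocks $v_{i1},\dots,v_{im}$ follow the first $N$ coordinates, with zeros elsewhere. Define
$$
Q_i(x,y)=x_i+x^{\mathsf T}A_iy,\qquad i\in[N].
$$
For $|S|\ge d$, the matrix $\sum_{i\in S}A_i$ has rank at least
$$
r_2=(1-3/\beta)\,\beta m=(1-o(1))\,n .
$$

Because of the summands $x_i$, both $H$ and $Q$ map the uniform distribution to the uniform distribution. The four functions are
$$
f_n=f\circ H,\qquad g_n=g\circ H,\qquad F_n=f\circ Q,\qquad G_n=g\circ Q .
$$

**Theorem 12.** *The functions $g_n,G_n$ are DNFs of width $(\log n)^{O(1)}$, and $f_n,F_n$ are ANDs of at most $n$ such DNFs. All four have circuits as in (1).*

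*Proof.* The function $g$ is a DNF of width at most $\Lambda$, and $f$ is an AND of $2k\le n$ DNFs of width at most $\Lambda\lceil\log k\rceil$. Each $H_i$ and $Q_i$ depends on $(\log n)^{O(1)}$ variables. After substitution, every term depends on $(\log n)^{O(1)}$ variables and can be expanded into a DNF of that width.

For (1), compute each $H_i$ or $Q_i$ by a constant-depth tree of parities of fan-in $\beta$, writing each parity as a polynomial-size DNF. Then apply the circuits of Lemmas 9 and 4. ∎

### C. Threshold degree and approximate degree

**Theorem 13.** *Both $\deg_\pm(f_n)$ and $\widetilde\deg(g_n)$ are at least $(1/2-o(1))n$.*

*Proof.* The functions $\psi\circ H$ and $\varphi\circ H$ are linear combinations of parities of at least $r_1$ variables. They are therefore orthogonal to every polynomial $p$ of degree less than $r_1$.

If such a $p$ represented $f_n$ in sign, Lemma 10 would give $\mathbb E[p\cdot(\psi\circ H)]>0$. If it approximated $g_n$ within $1/3$, then (7) would give
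$$
\mathbb E[p\cdot(\varphi\circ H)]\ge\tfrac{11}{12}-\tfrac23>0 .
$$
Both contradict orthogonality. ∎

*Remark.* To share a bit $b$ among $n$ parties, draw $z\sim\mu_b$ and hand out the bits of a uniform element of $H^{-1}(z)$. The two densities differ by $\varphi\circ H$. So fewer than $r_1=(1/2-o(1))n$ parties learn nothing, while $f_n$ recovers $b$ without error. This is a secret-sharing scheme of the kind studied in [7], with linear privacy and depth-three reconstruction of quasipolynomial size.

### D. Discrepancy, sign-rank, and approximate rank

Let $\|\cdot\|$ denote the spectral norm. We use the following extension of Forster's theorem [11].

**Theorem 14** ([12])**.** *Let $\Psi$ be a real $2^n\times2^n$ matrix with no zero entry. Every real matrix with the same signs as $\Psi$ has rank at least $2^n\min_{x,y}|\Psi(x,y)|/\|\Psi\|$.*

**Theorem 15.** *We have*
$$
\mathrm{disc}(F_n)\le2^{-(1/2-o(1))n},\qquad \mathrm{rk}_\pm(F_n)\ge2^{(1/2-o(1))n},\qquad \widetilde{\mathrm{rk}}(G_n)\ge2^{(1-o(1))n}.
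$$

*Proof.* Suppose that $\sum_{i\in S}A_i$ has rank $r$. Up to row signs and permutations, the matrix $[(-1)^{\sum_{i\in S}Q_i(x,y)}]_{x,y}$ is the tensor product of a Hadamard matrix of order $2^r$ and an all-ones matrix of order $2^{n-r}$. Its norm is $2^{n-r/2}$.

Let $\Psi=\psi\circ Q$ and $\Theta=\varphi\circ Q$. The Fourier coefficients of $\psi$ and $\varphi$ vanish for $|S|<d$, and are otherwise at most 1 and 2 in absolute value, respectively. Therefore
$$
\|\Psi\|\le2^{N+n-r_2/2},\qquad \|\Theta\|\le2^{N+1+n-r_2/2}. \tag{8}
$$

The matrix $\Psi$ has the signs of $2F_n-1$, and its entries are at least $2^{-5N}$ in absolute value. Theorem 14 and (8) give $\mathrm{rk}_\pm(F_n)\ge2^{r_2/2-6N}$.

For discrepancy, take $\pi$ proportional to $|\Psi|$. The sum of $\Psi$ over any rectangle is at most $2^n\|\Psi\|$ in absolute value, so
$$
\mathrm{disc}(F_n)\le\frac{2^n\|\Psi\|}{4^n\,2^{-5N}}\le2^{6N-r_2/2}.
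$$

Finally, let $X$ be within $1/3$ of $G_n$ in every entry. Since $Q$ is uniformly distributed, (7) gives $\langle\Theta,X\rangle\ge4^n/4$. On the other hand, bounding the trace norm by the Frobenius norm,
$$
\langle\Theta,X\rangle\le\|\Theta\|\sqrt{\mathrm{rank}\,X}\;\|X\|_{\mathrm F}\le\|\Theta\|\sqrt{\mathrm{rank}\,X}\cdot2^{n+1}.
$$
By (8), $\mathrm{rank}\,X\ge2^{r_2-2N-8}$.

The three claims follow because $r_2=(1-o(1))n$ and $N=o(n)$. ∎
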